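\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Prim}{Prim}
\newcommand*{\K}{\textup K}
\newcommand*{\KK}{\textup{KK}}
\newcommand*{\E}{\textup E}
\newcommand*{\Kc}{\underline{\K}}
\newcommand*{\FK}{\underline{\textup{FK}}}
\newcommand*{\Ecat}{\mathfrak E}
\newcommand*{\Boot}{\mathcal B_{\E}}
\newcommand*{\Cont}{\textup C}
\newcommand*{\Cst}{\textup C^*}
\newcommand*{\Cuntz}{\mathcal O}
\newcommand*{\cov}{\mathcal U}
\newcommand*{\Open}{\mathbb O}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Mat}{\mathbb M}
\newcommand*{\III}{\mathbb I}
\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\N}{\mathbb N}
\newcommand*{\up}{{\uparrow}}
\newcommand*{\blank}{-}
\newcommand*{\into}{\rightarrowtail}
\newcommand*{\prto}{\twoheadrightarrow}
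\newcommand*{\defeq}{\mathrel{\vcentcolon=}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}
\title[A Universal Multicoefficient Theorem over arbitrary spaces]{A Universal Multicoefficient Theorem for $\Cst$-algebras over arbitrary second countable spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Universal Multicoefficient Theorem for $\E$-theory over every second countable space~$X$ and show that it characterises the bootstrap class. For locally compact sober~$X$ we determine the range of the invariant. This classifies the separable, nuclear, stable, $\Cuntz_\infty$-absorbing $\Cst$-algebras whose ideals satisfy the UCT. It also shows that every second countable, locally compact, sober space is the primitive ideal space of a separable nuclear $\Cst$-algebra. For compact metrisable~$X$, we prove that cyclic coefficients suffice for such a theorem only if $X$ is totally disconnected.
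\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Kirchberg~\cite{Kirchberg}, proved in full by Gabe~\cite{Gabe:Oinfty}, a separable, nuclear, stable, $\Cuntz_\infty$-absorbing $\Cst$-algebra with primitive ideal space~$X$ is determined by its $\KK(X)$-equivalence class. By~\cite{Gabe:lifting}, we may use the theory $\E(X)$ of Dadarlat and Meyer~\cite{DM} in place of $\KK(X)$. A classification by algebraic data then needs a Universal Coefficient Theorem (UCT).

Dadarlat and Meyer proved such a theorem for totally disconnected compact metrisable spaces \cite[Theorem~6.11]{DM}, extending the Universal Multicoefficient Theorem of Dadarlat and Loring~\cite{DL}. For finite spaces, the scope of filtrated $\K$-theory is determined in \cite{MN,BK}. Over the interval and other finite-dimensional compact spaces, there are classification theorems under restrictions such as rationality of the $\K$-groups \cite{BD,Bentmann}. Bunke~\cite{Bunke} has described an $\infty$-categorical version of $\E(X)$ by sheaves or cosheaves when $X$ is locally compact Hausdorff or a union of finite open subspaces; this description is homotopical rather than algebraic. Here we remove all hypotheses on the second countable space~$X$.

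Our invariant is $\K$-theory with coefficients, where a coefficient may involve several ideals at once. A \emph{coefficient algebra} is a $\Cst$-algebra~$R$ over a finite set of open subsets of~$X$ whose fibres lie in the bootstrap class and have finitely generated $\K$-theory. It defines a countable group $\Kc(A;R)$ for each separable $\Cst$-algebra~$A$ over~$X$. A single open subset~$U$ yields the groups $\K_*(A(U);\Z/m)$, and all other coefficients are obtained from these by finitely many mapping cones. Together, these groups form a module $\Kc_X(A)$ over the category~$\Lambda_X$ of coefficient algebras.

Our first main result is a natural exact sequence
\[
\Ext_{\Lambda_X}\bigl(\Kc_X(A),\Kc_X(SB)\bigr)\into \E_0(X;A,B)\prto
\Hom_{\Lambda_X}\bigl(\Kc_X(A),\Kc_X(B)\bigr).
\]
For any second countable space~$X$, it holds for all separable~$B$ if and only if $A$ lies in the bootstrap class $\Boot(X)$ of~\cite{DM} (Theorems \ref{the:UMCT} and~\ref{the:converse}). If $X$ is totally disconnected, compact and metrisable, it is the sequence of Dadarlat and Meyer.

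Our second main result is the range of the invariant. A \emph{Dini space} is a second countable, locally compact, sober space; the primitive ideal space of a separable $\Cst$-algebra is always of this kind. We call a $\Lambda_X$-module \emph{admissible} if it is exact, has countable values and satisfies descent for open covers. Theorem~\ref{the:classification} says that
\[
A\mapsto \bigl(\Prim A,\ \Kc_{\Prim A}(A)\bigr)
\]
is a bijection, on isomorphism classes, from the separable, nuclear, stable, $\Cuntz_\infty$-absorbing $\Cst$-algebras whose ideals satisfy the UCT onto the pairs of a Dini space~$X$ and an admissible $\Lambda_X$-module.

In particular, every Dini space is the primitive ideal space of a separable nuclear $\Cst$-algebra. Harnisch and Kirchberg~\cite{HK} characterised these primitive ideal spaces by the existence of a suitable map from a locally compact Polish space, and they recorded as unsolved whether all Dini spaces occur, even without nuclearity. The coherent case was announced by Ioffe and Kirchberg, see~\cite{Kirchberg:talk}. Proposition~\ref{pro:Dini} constructs the required map in general.

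The invariant is larger than filtrated $\K$-theory with $\Z/m$-coefficients, and this cannot be avoided. Over a compact metrisable space~$X$, all homomorphisms of the smaller invariant lift to $\E(X)$ only if $X$ is totally disconnected. If $\dim X\ge2$, the smaller invariant does not even classify continuous fields of Kirchberg algebras (Theorem~\ref{the:sharp}). Corollary~\ref{cor:minimal} gives a similar obstruction for any invariant that detects fewer morphisms than ours. We do not decide whether the smaller invariant classifies fields over $[0,1]$, and we do not describe~$\Lambda_X$ by generators and relations.

The idea of using all finite objects as coefficients comes from the representability theorems of Adams~\cite{Adams} and Neeman~\cite{Neeman}. Dell'Ambrogio, Stevenson and \v{S}\v{t}ov\'{\i}\v{c}ek~\cite{DSS} adapted it to Kasparov theory, and for finite~$X$ the exact sequence above is an instance of their results. Those results require compact generators inside the category under study. Our coefficient algebras are not $\Cst$-algebras over~$X$, and this is what allows $X$ to be arbitrary.

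\section{K-theory with coefficients over a space}

All spaces are second countable. All $\Cst$-algebras are separable, except for products, their quotients and multiplier algebras. We use the notation of~\cite{DM} and the numbering of its arXiv version. Thus $\Open(X)$ is the lattice of open subsets, $\Ecat(X)$ is the $\E$-theory category, $S$ is the suspension, and $\Boot(X)$ consists of those~$A$ for which all $A(U)$ lie in the $\E$-theoretic bootstrap class~$\Boot$. A nuclear $\Cst$-algebra lies in~$\Boot$ if and only if it satisfies the UCT. Let $\III_0=\C$ and let $\III_m$ for $m\ge2$ be the mapping cone of the unital map $\C\to\Mat_m$, so that $\K_*(A;\Z/m)=\E_*(\III_m,A)$.

We need the following facts from \cite[Section~2 and Theorems 3.10 and~4.6]{DM}.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} $\E_0(X;A,B)$ consists of homotopy classes of asymptotic morphisms from $SA\otimes\Comp$ to $SB\otimes\Comp$ that asymptotically respect the ideals of all open subsets. This condition passes to unions of open subsets.
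\item\label{E2} $\Ecat(X)$ is triangulated and has countable direct sums. Extensions give exact triangles, and inductive limits are homotopy colimits.
\item\label{E3} A morphism $\theta\colon A\to B$ in $\Ecat(X)$ is invertible if all $\theta(U)\in\E_0(A(U),B(U))$ are. If $A,B\in\Boot(X)$, it suffices that all $\theta(U)$ be invertible on $\K$-theory.
\end{enumerate}
A \emph{homology theory} is a homological functor to Abelian groups that preserves countable direct sums. It maps homotopy colimits to inductive limits.

\subsection{Coefficient algebras}

Let $P\subseteq\Open(X)$ be finite. We declare a subset of~$P$ open if, with any member, it contains all smaller members of~$P$. Let $R$ be a $\Cst$-algebra over~$P$; we call the members of~$P$ its \emph{labels}. For $V\in\Open(X)$, let $R(V)$ be the ideal for the open set $\{W\in P: W\subseteq V\}$, and let $R^V$ be the quotient for the closed set $\{W\in P: W\supseteq V\}$. Let $i_VD$ be the $\Cst$-algebra~$D$ placed at the point~$V$, and put $\C_V\defeq i_V\C$. By \cite[(4.3) and (4.4)]{DM},
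\begin{equation}\label{eq:adjoint}
\E_*(P;i_VD,R)\cong\E_*\bigl(D,R(V)\bigr),\qquad
\E_*(P;R,i_VD)\cong\E_*(R^V,D)
\end{equation}
for $V\in P$. A maximal chain of open subsets of~$P$ exhibits~$R$ as an iterated extension of algebras $i_VD_V$ with $V\in P$. We call the $D_V$ the \emph{fibres} of~$R$.

\begin{definition}
A \emph{coefficient algebra} for~$X$ is a $\Cst$-algebra over a finite subset of $\Open(X)$ whose fibres lie in~$\Boot$ and have finitely generated $\K$-theory.
\end{definition}

The coefficient algebras over~$P$ form a triangulated subcategory of $\Ecat(P)$. If $P\subseteq P'$, then $P$ is a subspace of~$P'$, so that the exact functor $\Ecat(P)\to\Ecat(P')$ is fully faithful by~\ref{E1}. Taking the union over all~$P$, we get an essentially small triangulated category~$\Lambda_X$ of coefficient algebras. For $\mathcal S\subseteq\Open(X)$, let $\Lambda_{\mathcal S}$ be the triangulated subcategory of those with labels in~$\mathcal S$.

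A \emph{$\Lambda_X$-module} is an additive contravariant functor~$M$ from~$\Lambda_X$ to Abelian groups. It is \emph{exact} if it maps exact triangles to exact sequences. We write $M_*(R)\defeq M(R)\oplus M(SR)$.

Let $A$ be a $\Cst$-algebra over~$X$ and let $R\in\Lambda_X$. Choose a finite set $P\subseteq\Open(X)$ that contains $X$ and the labels of~$R$ and is closed under intersections. Map $x\in X$ to the smallest member of~$P$ containing~$x$. This map is continuous and turns~$A$ into a $\Cst$-algebra over~$P$, with $A(V)$ unchanged for $V\in P$.

\begin{definition}
Let $\Kc(A;R)\defeq\E_0(P;R,A)$, and let $\Kc_X(A)$ be the $\Lambda_X$-module $R\mapsto\Kc(A;R)$.
\end{definition}

This does not depend on~$P$. Indeed, each $R(V)$ is the sum of the ideals $R(W)$ for the original labels $W\subseteq V$, so that only those labels matter in the condition in~\ref{E1}. The composition product makes $\Kc_X$ a functor from $\Ecat(X)$ to exact modules. Equation~\eqref{eq:adjoint} gives
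\[
\Kc(A;i_V\III_m)\cong\K_0(A(V);\Z/m),\qquad \Lambda_X(\C_V,R)\cong\K_0\bigl(R(V)\bigr).
\]

\begin{lemma}\label{lem:generate}
Let $\mathcal S\subseteq\Open(X)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The objects $\C_V$ for $V\in\mathcal S$ generate $\Lambda_{\mathcal S}$ under suspensions and cones. Hence a homomorphism of exact modules $M\to M'$ is invertible on~$\Lambda_{\mathcal S}$ if $M_*(\C_V)\to M'_*(\C_V)$ is invertible for all $V\in\mathcal S$.
\item If $\mathcal S$ is countable, then $\Lambda_{\mathcal S}$ is equivalent to a countable category.
\item Each $\Kc(\blank;R)$ is a homology theory on $\Ecat(X)$ with countable values.
\end{enumerate}
\end{lemma}

\begin{proof}
By the UCT, each fibre of a coefficient algebra is $\E$-equivalent to a finite sum of algebras $\III_m$ and $S\III_m$. This and the Five Lemma give~(a). Now~(c) and the countability of the morphism groups of~$\Lambda_X$ reduce to properties of ordinary $\K$-theory. Hence only countably many isomorphism classes arise from countably many generators by taking cones. This gives~(b).
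\end{proof}

\subsection{Descent}

Let $(W_n)$ be a countable open cover of $V\in\Open(X)$, meaning that $V=\bigcup W_n$. We allow finite covers and the empty cover of~$\emptyset$. Let $\Delta_N$ be the simplex with vertices $1,\dotsc,N$. Give the point with barycentric coordinates $(t_n)$ the label $\bigcap\{W_n: t_n>0\}$. This makes $\Cont(\Delta_N)$ a coefficient algebra, similar to the representing objects in~\cite{MN}. The restriction maps $\Cont(\Delta_{N+1})\to\Cont(\Delta_N)$ and the unital maps $\C_V\to\Cont(\Delta_N)$ are equivariant.

\begin{definition}
A module~$M$ satisfies \emph{descent} for this cover if the resulting map
\[
\varinjlim_N M_*\bigl(\Cont(\Delta_N)\bigr)\to M_*(\C_V)
\]
is invertible. For a finite cover, the limit is its last term, and $\Cont(\Delta_0)=0$. We call~$M$ \emph{admissible} if it is exact, all groups $M(R)$ are countable, and it satisfies descent for all countable open covers of open subsets.
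\end{definition}

\begin{lemma}\label{lem:descent}
The module $\Kc_X(A)$ is admissible for every $\Cst$-algebra~$A$ over~$X$. The module $\Lambda_X(\blank,R)$ satisfies descent for the cover $V=\bigcup W_n$ if each label of~$R$ contained in~$V$ is contained in some~$W_n$.
\end{lemma}

\begin{proof}
Let $B$ be a $\Cst$-algebra over a finite set~$P$ that contains $V$ and the labels of $\Cont(\Delta_N)$. Put $B_N\defeq B(W_1)+\dotsb+B(W_N)$. We claim that the maps
\[
\E_*(P;\Cont(\Delta_N),B)\leftarrow\E_*(P;\Cont(\Delta_N),B_N)\to\E_*(P;\C_V,B_N)=\K_*(B_N)
\]
are invertible. For $W\in P$, the quotient $\Cont(\Delta_N)^W$ consists of the functions on the face spanned by $\{n\le N: W\subseteq W_n\}$. The algebra $B/B_N$ is an iterated extension of algebras $i_WD$ for which this face is empty, and $B_N$ is an iterated extension of algebras $i_WD$ for which it is contractible and $W\subseteq V$. So the claim follows from~\eqref{eq:adjoint} and the Five Lemma.

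These isomorphisms identify the descent map for $B=A$ or $B=R$ with the canonical map $\varinjlim\K_*(B_N)\to\K_*(B(V))$. In both cases, $\bigcup B_N$ is dense in $B(V)$.
\end{proof}

\section{The Universal Multicoefficient Theorem}

Fix a countable basis~$\cov$ of~$X$ that contains~$X$ and is closed under finite intersections. If $\omega$ is a cover $U=\bigcup W_n$ with $U,W_n\in\cov$, put
\[
\cov_\omega\defeq\{V\in\cov: V\not\subseteq U\text{, or }V\subseteq W_n\text{ for some }n\}.
\]
In this section we only need the trivial cover of~$X$, for which $\cov_\omega=\cov$. The general case is used in Section~\ref{sec:range}.

\begin{proposition}\label{pro:approx}
Let $M$ be admissible and let $\omega$ be as above. There is a sequence $R_1\to R_2\to\dotsb$ in $\Lambda_{\cov_\omega}$ with $M\cong\varinjlim\Lambda_X(\blank,R_k)$.
\end{proposition}

\begin{proof}
Consider the category of pairs $(R,\xi)$ with $R\in\Lambda_{\cov_\omega}$ and $\xi\in M(R)$. Two pairs map to their direct sum. If $f,g\colon(R,\xi)\to(R',\xi')$ are parallel morphisms, then $(f-g)^*\xi'=0$, so that $\xi'$ extends to the cone of $f-g$. Thus this category is filtered. It is essentially countable by Lemma~\ref{lem:generate}, and so it has a cofinal sequence $(R_k,\xi_k)$. Put $M'\defeq\varinjlim\Lambda_X(\blank,R_k)$. This is an exact module, and the $\xi_k$ define a homomorphism $M'\to M$ that is invertible on~$\Lambda_{\cov_\omega}$.

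Let $V\in\cov\setminus\cov_\omega$. Then $V$ is covered by the sets $V\cap W_n$. A member of~$\cov_\omega$ contained in~$V$ is contained in one of them, so that $M'$ satisfies descent for this cover by Lemma~\ref{lem:descent}. The associated algebras $\Cont(\Delta_N)$ have labels in~$\cov_\omega$. Hence $M'_*(\C_V)\cong M_*(\C_V)$. By Lemma~\ref{lem:generate}, $M'\to M$ is invertible on~$\Lambda_\cov$.

Finally, cover an arbitrary open set~$V$ by all members of~$\cov$ contained in it. The same argument gives $M'_*(\C_V)\cong M_*(\C_V)$. Thus $M'\cong M$.
\end{proof}

\begin{theorem}\label{the:UMCT}
Let $X$ be a second countable space and let $A$ and~$B$ be separable $\Cst$-algebras over~$X$ with $A\in\Boot(X)$. There is a natural exact sequence
\[
\Ext_{\Lambda_X}\bigl(\Kc_X(A),\Kc_X(SB)\bigr)\into \E_0(X;A,B)\prto
\Hom_{\Lambda_X}\bigl(\Kc_X(A),\Kc_X(B)\bigr),
\]
in which the second map is given by the functor~$\Kc_X$.
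\end{theorem}

\begin{proof}
We first place $A$, $B$ and the objects of~$\Lambda_\cov$ over one space. Let $Y$ be the set of filters in~$\cov$, that is, of subsets that contain~$X$ and are closed under finite intersections and under passing to larger members of~$\cov$. The sets $\widehat U\defeq\{y\in Y:U\in y\}$ for $U\in\cov$ are closed under finite intersections and form a countable basis for a topology on~$Y$. Map $x\in X$ to $\{U\in\cov:x\in U\}$, and map $V$ in a finite set $P\subseteq\cov$ to $\{U\in\cov:V\subseteq U\}$. The preimages of~$\widehat U$ are $U$ and $\{V\in P:V\subseteq U\}$, respectively. Hence~\ref{E1} gives
\begin{gather*}
\E_0(Y;A,B)=\E_0(X;A,B),\\
\E_0(Y;R,B)=\Kc(B;R),\qquad \E_0(Y;R,R')=\Lambda_X(R,R')
\end{gather*}
for $R,R'\in\Lambda_\cov$, compatibly with products. Moreover, $A$ and all objects of~$\Lambda_\cov$ lie in $\Boot(Y)$.

Write $\Kc_X(A)\cong\varinjlim\Lambda_X(\blank,R_k)$ with $R_k\in\Lambda_\cov$, using Proposition~\ref{pro:approx}. This isomorphism is given by compatible morphisms $R_k\to A$ in $\Ecat(Y)$. They induce a morphism $\xi\colon R_\infty\to A$ from the homotopy colimit $R_\infty\in\Boot(Y)$. For $U\in\cov$, it induces the isomorphism
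\[
\K_*\bigl(R_\infty(\widehat U)\bigr)=\varinjlim\K_*\bigl(R_k(U)\bigr)\cong\K_*\bigl(A(U)\bigr).
\]
By Mayer--Vietoris sequences, $\xi$ is invertible on the $\K$-theory of finite unions of sets~$\widehat U$. By continuity of $\K$-theory, the same holds for all open subsets of~$Y$. Thus $\xi$ is invertible by~\ref{E3}, and we get an exact triangle
\begin{equation}\label{eq:triangle}
SA\to\bigoplus R_k\xrightarrow{1-\textup{shift}}\bigoplus R_k\to A
\end{equation}
in $\Ecat(Y)$.

The module $F\defeq\bigoplus\Lambda_X(\blank,R_k)$ is projective, and $1-\textup{shift}$ gives a projective resolution $F\into F\prto\Kc_X(A)$. By the Yoneda Lemma,
\[
\E_0\Bigl(Y;\bigoplus R_k,B\Bigr)=\prod\Kc(B;R_k)=\Hom_{\Lambda_X}\bigl(F,\Kc_X(B)\bigr).
\]
So the long exact sequence obtained by applying $\E_*(Y;\blank,B)$ to~\eqref{eq:triangle} yields the asserted extension.

If $\Kc_X(\theta)=0$, then an exact triangle $SB\to C\to A\xrightarrow{\theta}B$ gives a module extension $\Kc_X(SB)\into\Kc_X(C)\prto\Kc_X(A)$. The identity of~$A$ extends to a morphism from~\eqref{eq:triangle} to this triangle. Hence the class of this extension is, up to a fixed sign, the element of $\Ext$ that corresponds to~$\theta$. This description involves no choices and proves naturality.
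\end{proof}

\begin{remark}
Let $X$ be totally disconnected, compact and metrisable, and let $\cov$ consist of the clopen sets. Let $R$ be a coefficient algebra over a finite set $P\subseteq\cov$ that contains~$X$ and is closed under intersections. The fibres $X_V$ of the map $X\to P$ are clopen, so that $\Kc(A;R)\cong\bigoplus_{V\in P}\E_0(R^V,A(X_V))$ by~\eqref{eq:adjoint}. This is naturally a finite sum of groups $\K_i(A(X_V);\Z/m)$. By Proposition~\ref{pro:approx}, $\Kc_X(\theta)=0$ if and only if $\theta$ vanishes on $\K$-theory with cyclic coefficients. Thus Theorem~\ref{the:UMCT} and \cite[Theorem~6.11]{DM} describe the same subgroup and the same quotient of $\E_0(X;A,B)$.
\end{remark}

Recall that $A$ is \emph{tight} if the map $\Prim A\to X$ is a homeomorphism. It is \emph{continuous} if $\bigcap_\lambda A(U_\lambda)=A(U)$ for each family of open sets~$U_\lambda$, where $U$ is the interior of $\bigcap U_\lambda$. Tight algebras and algebras over finite spaces are continuous. The main result of~\cite{Gabe:lifting} says that
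\begin{equation}\label{eq:Gabe}
\KK(X;A,B)\cong\E_0(X;A,B)\quad\text{if $A,B$ are nuclear and $A$ is continuous.}
\end{equation}

\begin{corollary}\label{cor:lift}
Let $A,B\in\Boot(X)$. Every isomorphism $\Kc_X(A)\to\Kc_X(B)$ lifts to an $\E(X)$-equivalence. If $A$ and~$B$ are tight, nuclear, stable and $\Cuntz_\infty$-absorbing, it lifts to a $^*$-isomorphism over~$X$. The same holds for unital instead of stable algebras if the isomorphism preserves the class of the unit in~$\K_0$.
\end{corollary}

\begin{proof}
A lifting exists by Theorem~\ref{the:UMCT} and is invertible by~\ref{E3}. Under the further hypotheses, it is a $\KK(X)$-equivalence by~\eqref{eq:Gabe}, and Kirchberg's Classification Theorem \cite[Theorem~G]{Gabe:Oinfty} lifts it to a $^*$-isomorphism.
\end{proof}

\section{Nuclear algebras with a prescribed primitive ideal space}

In this section, $X$ is a Dini space. Thus each point has a neighbourhood basis of compact sets, and each completely prime filter in $\Open(X)$ is the open neighbourhood filter of a unique point. Here a filter is completely prime if, whenever it contains a union, it contains one of the sets in that union.

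For open sets, we write $V\Subset U$ if $V\subseteq K\subseteq U$ for a compact set~$K$. In that case $V\Subset O\Subset U$ for some open set~$O$. For $T\subseteq X$, let $\up T$ be the intersection of all open sets containing~$T$. We have $\up T=\bigcup_{x\in T}\up x$.

\begin{proposition}\label{pro:Dini}
There are a second countable, locally compact Hausdorff space~$Q$ and a continuous map $f\colon Q\to X$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\up f(W)$ is open for each $W\in\Open(Q)$;
\item $\up f(f^{-1}(U))=U$ for each $U\in\Open(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(\mathcal V_n)_{n\ge0}$ list the finite subsets of the basis~$\cov$, each infinitely often. We construct a forest whose vertices~$s$ carry open sets $\emptyset\ne V_s\Subset V_s'$. There is one root for each such pair in~$\cov$.

Given a vertex~$s$ of depth $n\ge0$, choose open sets
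\[
V_s=O_{s,0}\Subset O_{s,1}\Subset\dotsb\Subset O_{s,2^n+1}\Subset V_s'.
\]
For each $j\in\{0,\dotsc,2^n\}$, give~$s$ finitely many children~$r$ of \emph{weight} $w(r)=j2^{-n}$, such that their sets $V_r$ cover $O_{s,j}$ and $V_r\Subset V_r'\subseteq O_{s,j+1}$. If $V_s'\subseteq\bigcup\mathcal V_n$, we also require that each $V_r'$ be contained in a member of~$\mathcal V_n$. This is possible by local compactness, because there is a compact set between $O_{s,j}$ and $O_{s,j+1}$.

Let $\Omega$ be the space of infinite paths $c=(c_0,c_1,\dotsc)$ that start at a root. The sets $[s]$ of paths through~$s$ form a countable basis of compact open sets. For $c\in\Omega$, we have $V'_{c_{n+1}}\Subset V'_{c_n}$, so that the open sets containing some $V'_{c_n}$ form a filter. This filter is completely prime. Indeed, let $V'_{c_n}\subseteq\bigcup U_\lambda$. Then $V'_{c_{n+1}}$ lies in the union of a finite set $\mathcal V\subseteq\cov$ whose members are each contained in some~$U_\lambda$. If $m>n$ and $\mathcal V_m=\mathcal V$, then $V'_{c_{m+1}}$ is contained in some~$U_\lambda$. Let $g(c)\in X$ be the point defined by this filter. The map~$g$ is continuous because $g^{-1}(U)=\bigcup\{[s]:V'_s\subseteq U\}$.

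The children of weight~$0$ of a vertex~$s$ cover~$V_s$. Choosing such children repeatedly, we get:
\begin{itemize}
\item[$(*)$] if $x\in V_s$, there is $c\in[s]$ with $x\in\up g(c)$ whose vertices after~$s$ all have weight~$0$.
\end{itemize}
The function $\tau(c)\defeq\sum_{n\ge1}w(c_n)\in[0,\infty]$ is lower semicontinuous. Hence
\[
Q\defeq\{(c,t)\in\Omega\times[0,1):\tau(c)\le t\}
\]
is closed in $\Omega\times[0,1)$ and therefore locally compact. Put $f(c,t)\defeq g(c)$. Given $x\in U$, apply~$(*)$ to a root~$s$ with $x\in V_s$ and $V'_s\subseteq U$. This proves~(ii).

It suffices to prove~(i) for $W=Q\cap([s]\times I)$, where $I$ is a relatively open interval in $[0,1)$ with supremum~$b$. Then
\[
f(W)=\{g(c):c\in[s],\ \tau(c)<b\}.
\]
Take such a path~$c$. Choose $n$ at least the depth of~$s$ with $\tau(c)+2^{-n}<b$, and write $w(c_{n+1})=j2^{-n}$. Then $j+1\le2^n$, and $O\defeq O_{c_n,j+1}$ is an open neighbourhood of~$g(c)$. Each $x\in O$ lies in~$V_r$ for a child~$r$ of~$c_n$ of weight $(j+1)2^{-n}$. By~$(*)$, there is $c'\in[r]\subseteq[s]$ with $x\in\up g(c')$ and $\tau(c')\le\tau(c)+2^{-n}<b$. Thus $\up g(c)\subseteq O\subseteq\up f(W)$. So $\up f(W)$ is open.
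\end{proof}

By~(ii), the map $U\mapsto f^{-1}(U)$ is injective. If an open set~$W$ is contained in all $f^{-1}(U_\lambda)$, then $\up f(W)$ lies in the interior of $\bigcap U_\lambda$ by~(i). Hence $\Cont_0(Q,D)$ is a continuous $\Cst$-algebra over~$X$ for every $\Cst$-algebra~$D$.

\begin{lemma}\label{lem:continuous}
Every nuclear $\Cst$-algebra~$A$ over~$X$ is $\E(X)$-equivalent to a continuous nuclear one.
\end{lemma}

\begin{proof}
Let $\psi\colon\Prim A\to X$ be the structure map and let $\cov=\{U_1,U_2,\dotsc\}$. Put $CA\defeq\Cont_0((0,1],A)$. For $a\in CA$ and $\mathfrak p\in\Prim A$, write $a(0)\defeq0$ and $\|a\|_{\mathfrak p}\defeq\max_t\|a(t)+\mathfrak p\|$. We first present $CA$ as a quotient of a continuous algebra.

Given $\mathfrak p$ and~$n$, let $N$ be the intersection of those $U_1,\dotsc,U_n$ that contain $\psi(\mathfrak p)$. By Proposition~\ref{pro:Dini}, there is $q_0\in f^{-1}(N)$ with $\psi(\mathfrak p)\in\up f(q_0)$. Choose a continuous function $h\colon Q\to[0,1]$ with compact support in $f^{-1}(N)$ that equals~$1$ on an open neighbourhood~$W$ of~$q_0$. Then $V_{\mathfrak p,n}\defeq\up f(W)$ is an open neighbourhood of $\psi(\mathfrak p)$. Define a $^*$-homomorphism
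\[
\varphi_{\mathfrak p,n}\colon CA\to D_{\mathfrak p}\defeq\Cont_0(Q\times(0,1],A/\mathfrak p),\qquad
\varphi_{\mathfrak p,n}(a)(q,t)\defeq a\bigl(t\,h(q)\bigr)+\mathfrak p.
\]
It maps $CA(U_i)$ into $D_{\mathfrak p}(U_i)$ for $i\le n$: either $N\subseteq U_i$, or $A(U_i)\subseteq\mathfrak p$. If $U$ is open and $V_{\mathfrak p,n}\not\subseteq U$, then $f(q)\notin U$ for some $q\in W$. Thus
\begin{equation}\label{eq:lower}
\|\varphi_{\mathfrak p,n}(a)+D_{\mathfrak p}(U)\|\ge\|a\|_{\mathfrak p}\qquad\text{if }V_{\mathfrak p,n}\not\subseteq U.
\end{equation}

Let $(a_m)$ be dense in~$CA$. The set $K_{m,l}\defeq\{\mathfrak p:\|a_m\|_{\mathfrak p}\ge1/l\}$ is compact, being the image of a compact subset of $\Prim CA=(0,1]\times\Prim A$. Choose finite sets $F_n\subseteq\Prim A$ such that, for all $m,l\le n$, the sets $V_{\mathfrak p,n}$ with $\mathfrak p\in F_n\cap K_{m,l}$ cover $\psi(K_{m,l})$. Put $D_n\defeq\bigoplus_{\mathfrak p\in F_n}D_{\mathfrak p}$ and $\varphi_n\defeq(\varphi_{\mathfrak p,n})_{\mathfrak p\in F_n}$. The induced map $CA\to\prod D_n/\bigoplus D_n$ is equivariant. By \cite[Lemma~2.24]{DM}, the pullback
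\[
E\defeq\Bigl\{(a,(d_n))\in CA\oplus\prod D_n:\|d_n-\varphi_n(a)\|\to0\Bigr\}
\]
is a $\Cst$-algebra over~$X$ and an extension of $CA$ by $\bigoplus D_n$ over~$X$. Here $E(U)$ is defined by the conditions $a\in CA(U)$ and $d_n\in D_n(U)$ for all~$n$.

The second condition implies the first. Indeed, if $a\notin CA(U)$, there are $\mathfrak q$ and~$l$ with $\psi(\mathfrak q)\notin U$ and $\|a\|_{\mathfrak q}>2/l$. Choose $m$ with $\|a-a_m\|<1/(2l)$, so that $\mathfrak q\in K_{m,l}$. For each $n\ge m,l$, there is $\mathfrak p\in F_n\cap K_{m,l}$ with $\psi(\mathfrak q)\in V_{\mathfrak p,n}$. Then $\|\varphi_n(a)+D_n(U)\|\ge1/(2l)$ by~\eqref{eq:lower}. Hence $d_n\notin D_n(U)$ for large~$n$. Since all $D_n$ are continuous, it follows that $E$ is continuous.

Let $\rho\colon E\prto A$ map $(a,(d_n))$ to $a(1)$, and put
\[
B\defeq\{e\in E\otimes\Cuntz_2:(\rho\otimes\textup{id})(e)\in A\otimes1\}.
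\]
By the same pullback lemma, $B$ is an extension of~$A$ by $\ker\rho\otimes\Cuntz_2$ over~$X$, with $B(U)=B\cap(E(U)\otimes\Cuntz_2)$. So $B$ is nuclear and continuous. The ideal $\ker\rho\otimes\Cuntz_2$ is zero in $\Ecat(X)$ by~\ref{E3}. Hence $B\to A$ is an $\E(X)$-equivalence.
\end{proof}

The next proof follows the bimodule construction of Harnisch and Kirchberg~\cite{HK}.

\begin{theorem}\label{the:tight}
Let $X$ be a Dini space. Every nuclear $\Cst$-algebra over~$X$ is $\E(X)$-equivalent to one that is tight, nuclear, stable and $\Cuntz_\infty$-absorbing. In particular, $X$ is the primitive ideal space of a separable nuclear $\Cst$-algebra.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:continuous}, we may start with a continuous nuclear algebra~$B$. After adding $\Cont_0(Q,\Cuntz_2)$ and tensoring with~$\Comp$, we may assume that $U\mapsto B(U)$ is injective and that $B$ is stable.

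For an ideal $J\subseteq B$, let $\Psi(J)$ be the largest ideal of the form $B(U)$ contained in~$J$. Then $\Psi(0)=0$, we have $\Psi(J)=B$ exactly for $J=B$, and $\Psi$ preserves arbitrary intersections because $B$ is continuous. For a separable, stable, nuclear~$B$, any map~$\Psi$ with these three properties has the form
\begin{equation}\label{eq:Psi}
\Psi(J)=\{b\in B:\eta(b)B\subseteq J\}
\end{equation}
for a nondegenerate $^*$-homomorphism $\eta\colon B\to\mathcal M(B)$. This is \cite[Proposition~2.15]{HK}, whose hypothesis holds by \cite[Theorem~6.11]{KR}; compare also \cite[Section~5]{Gabe:O2}.

Let $H$ be the direct sum of countably infinitely many copies of the Hilbert module~$B$ with the left action~$\eta$. Let $\mathcal T$ be its Toeplitz algebra, which is nuclear by \cite[Theorem~7.2]{Katsura}. Let $\mathcal T(U)$ be the ideal generated by $B(U)$. By~\eqref{eq:Psi}, $H_U\defeq H/HB(U)$ is a bimodule over $B/B(U)$, and the left action is faithful on each summand. The universal property identifies $\mathcal T/\mathcal T(U)$ with the Toeplitz algebra of~$H_U$. In particular, $\mathcal T(U)\cap B=B(U)$.

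Let $I$ be any ideal in~$\mathcal T$ and put $J\defeq I\cap B$. The Toeplitz relations give $\langle H,JH\rangle\subseteq J$. So $J=\Psi(J)$ by~\eqref{eq:Psi}, that is, $J=B(U)$ for some~$U$. A faithful representation of $\mathcal T/I$ on a Hilbert space~$\mathcal H$ gives a Toeplitz representation $(\sigma,\pi)$ of~$H_U$ with $\pi$ faithful on $B/B(U)$. By \cite[Theorem~3.1]{FR}, such a representation is faithful on the Toeplitz algebra if $B/B(U)$ acts faithfully on $(\sigma(H')\mathcal H)^\perp$ for each sum~$H'$ of finitely many summands. This subspace contains $\overline{\sigma(H'')\mathcal H}\cong H''\otimes_\pi\mathcal H$ for any further summand~$H''$, and the action there is faithful. Thus $I=\mathcal T(U)$.

So $U\mapsto\mathcal T(U)$ is an order isomorphism onto the ideal lattice of~$\mathcal T$. Since $X$ and $\Prim\mathcal T$ are sober, $\mathcal T$ is a tight $\Cst$-algebra over~$X$. The inclusions $B\to\mathcal T$ and $B/B(U)\to\mathcal T/\mathcal T(U)$ are $\KK$-equivalences by \cite[Theorem~4.4]{Pimsner}. Hence each $B(U)\to\mathcal T(U)$ is an $\E$-equivalence, and $B\to\mathcal T$ is an $\E(X)$-equivalence by~\ref{E3}. The algebra $\mathcal T\otimes\Cuntz_\infty\otimes\Comp$ has all the required properties. For the last assertion, start with the zero algebra.
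\end{proof}

\section{The range of the invariant}\label{sec:range}

Call a coefficient algebra \emph{standard} if it is nuclear and $\Cuntz_\infty$-absorbing and has finitely many ideals.

\begin{lemma}\label{lem:standard}
Each morphism in~$\Lambda_X$ between standard coefficient algebras comes from an equivariant $^*$-homomorphism. Each coefficient algebra is isomorphic in~$\Lambda_X$ to a standard one with the same labels.
\end{lemma}

\begin{proof}
Let $R$ and~$R'$ be standard algebras over a common finite set~$P$. By~\eqref{eq:Gabe} and nuclearity, $\Lambda_X(R,R')=\KK(P;R,R')=\KK_{\textup{nuc}}(P;R,R')$. Gabe's Existence Theorem \cite[Theorem~E]{Gabe:Oinfty} lifts each element of this group to an equivariant $^*$-homomorphism under the following hypotheses: $R$ is exact and continuous, $R'$ is $\Cuntz_\infty$-absorbing, and the action of~$P$ on~$R'$ preserves suprema and compact containment. The last condition holds because $R'$ has finitely many ideals.

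By Theorem~\ref{the:tight} for the Dini space~$P$, each nuclear coefficient algebra over~$P$ is isomorphic to a standard one. In particular, this applies to the algebras~$\C_V$, to suspensions of standard algebras, and to mapping cones of $^*$-homomorphisms between them. Now use the first assertion and Lemma~\ref{lem:generate}.
\end{proof}

\begin{theorem}\label{the:range}
Let $X$ be a Dini space. Every admissible $\Lambda_X$-module~$M$ is isomorphic to $\Kc_X(A)$ for a tight, nuclear, stable, $\Cuntz_\infty$-absorbing $A\in\Boot(X)$.
\end{theorem}

\begin{proof}
Consider the following countably many covers of sets $U\in\cov$: the cover by all $W\in\cov$ with $W\Subset U$, and all finite covers by members of~$\cov$. List them as $\omega_1,\omega_2,\dotsc$, each infinitely often.

Write $M\cong\varinjlim\Lambda_X(\blank,R^0_j)$ by Proposition~\ref{pro:approx}. The same proposition shows that each map $\Lambda_X(\blank,R^0_j)\to M$ factors through an object of $\Lambda_{\cov_{\omega_k}}$, for any given~$k$. The map from that object to~$M$ factors in turn through some~$R^0_l$. For large~$l$, the composite $R^0_j\to R^0_l$ is the connecting morphism. Interleaving in this way, we get
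\[
M\cong\varinjlim\Lambda_X(\blank,R_k)\qquad\text{with }R_k\in\Lambda_{\cov_{\omega_k}}.
\]
By Lemma~\ref{lem:standard}, we may assume that all $R_k$ are standard and that the connecting morphisms are equivariant $^*$-homomorphisms.

Let $A\defeq\varinjlim R_k$, a nuclear $\Cst$-algebra, and let $A_U\defeq\varinjlim R_k(U)$ for $U\in\cov$. Then $A_X=A$ and $A_U\cap A_V=A_UA_V=A_{U\cap V}$. For a listed cover $U=\bigcup W_n$, we have $R_k(U)=\sum R_k(W_n)$ for infinitely many~$k$. Hence $A_U$ is the closure of $\sum A_{W_n}$. For $\mathfrak p\in\Prim A$, the set
\[
y_{\mathfrak p}\defeq\{U\in\cov:A_U\not\subseteq\mathfrak p\}
\]
is therefore a filter that meets each listed cover of each of its members.

The filter in $\Open(X)$ generated by~$y_{\mathfrak p}$ is completely prime. Indeed, let $U\in y_{\mathfrak p}$ and $U\subseteq\bigcup O_\lambda$. There is $W\in y_{\mathfrak p}$ with $W\Subset U$. This~$W$ is a finite union of members of~$\cov$ that are each contained in some~$O_\lambda$, and one of them lies in~$y_{\mathfrak p}$. So there is a unique point $\psi(\mathfrak p)\in X$ with $y_{\mathfrak p}=\{U\in\cov:\psi(\mathfrak p)\in U\}$. The map~$\psi$ is continuous and makes~$A$ a $\Cst$-algebra over~$X$ with $A(U)=A_U$ for $U\in\cov$.

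Since all labels lie in~$\cov$, we get $A(V)=\varinjlim R_k(V)$ for every open set~$V$. Thus $A\in\Boot(X)$. Furthermore, the maps $R_k\to A$ induce a homomorphism $M\to\Kc_X(A)$ that is invertible on each $M_*(\C_V)$. It is invertible by Lemma~\ref{lem:generate}. Finally, apply Theorem~\ref{the:tight} to~$A$.
\end{proof}

An isomorphism between pairs $(X,M)$ means a homeomorphism together with a module isomorphism along the induced relabelling of coefficient algebras.

\begin{theorem}\label{the:classification}
The map $A\mapsto(\Prim A,\Kc_{\Prim A}(A))$ induces a bijection between the isomorphism classes of
\begin{itemize}
\item separable, nuclear, stable, $\Cuntz_\infty$-absorbing $\Cst$-algebras all of whose ideals satisfy the UCT, and
\item pairs $(X,M)$ of a Dini space~$X$ and an admissible $\Lambda_X$-module~$M$.
\end{itemize}
Every isomorphism between the invariants lifts to a $^*$-isomorphism.
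\end{theorem}

\begin{proof}
Combine Lemma~\ref{lem:descent}, Corollary~\ref{cor:lift} and Theorem~\ref{the:range}.
\end{proof}

\begin{theorem}\label{the:converse}
Let $A$ be a separable $\Cst$-algebra over any second countable space~$X$. If there is an exact sequence as in Theorem~\textup{\ref{the:UMCT}} for all separable~$B$, then $A\in\Boot(X)$.
\end{theorem}

\begin{proof}
View $A$ as a $\Cst$-algebra over the Dini space $X'\defeq\Prim A$. Theorems \ref{the:range} and~\ref{the:UMCT} give $A'\in\Boot(X')$ and a morphism $A'\to A$ that is invertible on~$\Kc_{X'}$. Push it forward to~$X$ and embed it in an exact triangle $SN\to A'\to A\to N$. Then $\K_*(N(U))=0$ for all~$U$, so that $\Kc_X(N)$ and $\Kc_X(SN)$ vanish. By assumption, $\E_0(X;A,N)=0$. So $A$ is a retract of~$A'$. The localising subcategory $\Boot(X)$ contains~$A'$ and is closed under retracts.
\end{proof}

\section{Smaller invariants do not suffice}

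Let $\N^+$ be the one-point compactification of $\{1,2,\dotsc\}$. The following construction twists an algebra along a convergent sequence, an idea taken from \cite{DE} and \cite[Example~6.14]{DM}. We view algebras over a closed subset of~$X$ as algebras over~$X$.

\begin{proposition}\label{pro:twist}
Let $T\subseteq X$ be closed, let $\pi\colon T\to\N^+$ be continuous, and put $Z_n\defeq\pi^{-1}(n)$. Let $A\in\Boot(T)$ and let $\theta_n\colon A(Z_n)\to B_n$ be morphisms in $\Boot(Z_n)$ for $n<\infty$. Assume that there are $R\in\Lambda_X$ and $\xi\in\Kc(A;R)$ with $\theta_n\circ\xi|_{Z_n}\ne0$ for all~$n$.

Then there are $E,E'\in\Boot(X)$ that are not $\E(X)$-equivalent, although $H(E)\cong H(E')$ for each homology theory~$H$ on $\Boot(X)$ that annihilates all~$\theta_n$. These isomorphisms commute with all natural transformations between such theories.
\end{proposition}

\begin{proof}
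Put $T_k\defeq\pi^{-1}\{k,k+1,\dotsc,\infty\}$ and $G_k\defeq B_1\oplus\dotsb\oplus B_{k-1}\oplus A(T_k)$. We have $A(T_k)=A(Z_k)\oplus A(T_{k+1})$. Define $G_k\to G_{k+1}$ by $\theta_k$ on $A(Z_k)$ and by the identity on the other summands. Let $E$ be the homotopy colimit. Define $E'$ in the same way with $0$ instead of~$\theta_k$. If $H$ annihilates all~$\theta_k$, then $H(E)$ and $H(E')$ are limits of the same inductive system. This gives the compatible isomorphisms.

Each element of $\Kc(E';R)$ comes from some~$G_k$, and then it restricts to~$0$ in $\Kc(E'(Z_n);R)$ for all $n\ge k$. In contrast, the image of~$\xi$ in $\Kc(E;R)$ restricts to $\theta_n\circ\xi|_{Z_n}\ne0$ in $\Kc(E(Z_n);R)=\Kc(B_n;R)$ for all~$n$. Since restriction is natural on $\Ecat(X)$, the objects $E$ and~$E'$ are not equivalent.
\end{proof}

\begin{corollary}\label{cor:minimal}
Let $\theta\colon A\to B$ be a morphism in $\Boot(X)$ with $\Kc_X(\theta)\ne0$. Consider a family of homology theories on $\Boot(X\times\N^+)$ that annihilate the copies of~$\theta$ on all slices $X\times\{n\}$, $n<\infty$. This family, with all its natural transformations, is not a complete invariant.
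\end{corollary}

\begin{proof}
Choose $\xi\in\Kc(A;R)$ with $\theta\circ\xi\ne0$. Replace each label~$V$ by $V\times\N^+$ and apply Proposition~\ref{pro:twist} to $\Cont(\N^+,A)$ and the constant element~$\xi$.
\end{proof}

From now on, $X$ is compact and metrisable. Filtrated $\K$-theory with coefficients, denoted $\FK(A)$, consists of the groups $\K_*(A(L);\Z/m)$ for locally closed $L\subseteq X$ and $m=0,2,3,\dotsc$. A homomorphism $\FK(A)\to\FK(B)$ must commute with all natural transformations between these functors on $\Ecat(X)$. If $V_n$ and~$V_n'$ increase to open sets $V$ and~$V'$, then
\begin{equation}\label{eq:limit}
\K_*\bigl(A(V\setminus V');\Z/m\bigr)=\varinjlim\K_*\bigl(A(V_n\setminus V'_n);\Z/m\bigr).
\end{equation}

\begin{lemma}\label{lem:cover}
For each $\Cst$-algebra~$A$ over~$X$, there is a morphism $\bigoplus_{i\in\N}\Cont_0(L_i,D_i)\to A$ in $\Ecat(X)$ that is surjective on $\FK$, where each $L_i$ is locally closed and each $D_i$ is some $\III_m$ or $S\III_m$.
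\end{lemma}

\begin{proof}
By~\eqref{eq:limit}, we only need to reach countably many classes. Let $x\in\E_0(D,A(V\cap G))$ with $V$ open, $G$ closed, and $D=\III_m$ or $S\III_m$. By continuity of $\E_0(D,\blank)$, the class~$x$ comes from $\E_0(D,A(W\cap\overline O))$ for open sets $W\Subset V$ and $O\supseteq G$. By \cite[Lemma~2.30]{DM}, this group is $\E_0(\overline W;\Cont(\overline W,D),A(W\cap\overline O))$. Restricting to~$O$ gives a morphism
\[
\Cont_0(\overline W\cap O,D)\to A(W\cap O)\to A.
\]
Over $V\cap G$, it maps the class of the constant embedding $D\to\Cont(\overline W\cap G,D)$ to~$x$.
\end{proof}

\begin{example}\label{exa:continua}
Assume that $X$ contains pairwise disjoint continua $Z_n$, $n\in\N^+$, such that $Z_n\to Z_\infty$ in the Hausdorff metric and $Z_\infty$ is not a point. We construct inequivalent objects of $\Boot(X)$ with isomorphic $\FK$.

The set $T\defeq\bigcup_{n\in\N^+}Z_n$ is closed and maps continuously to~$\N^+$. After discarding finitely many indices, we find points $z_n\ne z_n'$ in~$Z_n$ for $n\in\N^+$ with $z_n\to z_\infty$ and $z_n'\to z_\infty'$. They form disjoint closed sets $F\defeq\{z_n\}$ and $G\defeq\{z_n'\}$. Let
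\[
A\defeq\{a\in\Cont(T,\Cuntz_3):a(F)\subseteq\C\cdot1\}\in\Boot(T).
\]
Put $V\defeq X\setminus G$, and let $R$ be the third object in an exact triangle on $(1,-2)\colon\C_X\to\C_V\oplus\C_X$. The second summand gives a natural map $\Kc(B;R)\to\K_0(B)$. Its image consists of those~$y$ for which $2y$ comes from $\K_0(B(V))$, that is, $2y|_G=0$. Since $\K_0(\Cuntz_3)=\Z/2$, the class $[1_A]$ lifts to some $\xi\in\Kc(A;R)$.

For $n<\infty$, apply Lemma~\ref{lem:cover} over~$Z_n$ to get $C_n=\bigoplus_i\Cont_0(L_i,D_i)\to A(Z_n)$. Let $\theta_n\colon A(Z_n)\to B_n$ be the next map in an exact triangle. It vanishes on $\FK$. By Proposition~\ref{pro:twist}, it remains to show $\theta_n\circ\xi|_{Z_n}\ne0$.

Otherwise, $\xi|_{Z_n}$ lifts to $\Kc(C_n;R)$. Then $[1]\in\K_0(A(Z_n))$ is a finite sum of classes~$y_i$, where $y_i$ is the image of some $x_i\in\K_0(\Cont_0(L_i,D_i))$ with $2x_i(z_n')=0$. Since $Z_n$ is connected, the value $c_i\in\K_0(\Cuntz_3)$ of~$y_i$ at a point of~$Z_n$ does not depend on the point. If $\K_0(D_i)$ is torsion-free, then $x_i(z_n')=0$, so that $c_i=0$. Otherwise, $\K_0(D_i)$ is finite. Then $y_i(z_n)$ is a torsion element of $\K_0(A(\{z_n\}))=\Z$, so that again $c_i=0$. This contradicts $\sum c_i=[1]\ne0$.
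\end{example}

The next example is related to the phenomena found by Eilers, Restorff and Ruiz~\cite{ERR} for algebras with one distinguished ideal.

\begin{example}\label{exa:arc}
Let $X=[0,1]$. We construct a homomorphism of $\FK$ that does not lift to $\E(X)$.

For a unital $\Cst$-algebra~$D$, let $A_D\defeq\{a\in\Cont([0,1],D):a(0)\in\C\cdot1\}$, and let $J_D$ be the mapping cone of $\C\to D$. The mapping cone of $A_D\subseteq\Cont([0,1],D)$ is contractible over $(0,1]$. So it is equivalent to $i_0J_D$, the algebra $J_D$ placed at~$0$. We get a morphism $\kappa_D\colon i_0J_D\to A_D$. It is invertible over $[0,t)$, because $\Cont_0([0,t),D)$ is contractible. Over $[0,t]$, it is the canonical map $J_D\to\C\simeq A_D([0,t])$.

Let $A\defeq A_{\Mat_2}$ and $B\defeq A_{\Cuntz_3}$; both lie in $\Boot(X)$. We have $J_{\Mat_2}=\III_2$ and $J_{\Cuntz_3}\simeq\C$, and the canonical map $J_{\Cuntz_3}\to\C$ is multiplication by~$2$. Let $\beta$ generate $\E_0(\III_2,J_{\Cuntz_3})\cong\Z/2$. Put $C\defeq\Cont([0,1])\oplus\Cont_0((0,1],\Mat_2)\oplus i_0\III_2$ and define
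\begin{align*}
\gamma&\defeq(\text{inclusion},\text{inclusion},\kappa_{\Mat_2})\colon C\to A,\\
\delta&\defeq(0,0,\kappa_{\Cuntz_3}\circ i_0\beta)\colon C\to B.
\end{align*}
We claim that $\FK(\gamma)$ is surjective and that $\FK(\delta)$ vanishes on its kernel. By~\eqref{eq:limit} and additivity, it suffices to check this over intervals~$L$.
\begin{itemize}
\item If $0\notin L$, the second component of $\gamma(L)$ is invertible and $\delta(L)=0$.
\item If $L=[0,t]$ with $t\ge0$, the first component of $\gamma(L)$ is invertible, and $\delta(L)=0$ because $2\beta=0$.
\item If $L=[0,t)$, the third component of $\gamma(L)$ is invertible. Furthermore, $\delta(L)=\kappa_{\Cuntz_3}(L)\,\beta\,\kappa_{\Mat_2}(L)^{-1}\gamma(L)$, because the first summand of $C(L)$ is contractible, the second is equivalent to~$S\C$, and $\E_0(S\C,\C)=0$.
\end{itemize}
So there is a unique homomorphism $\alpha\colon\FK(A)\to\FK(B)$ with $\alpha\circ\FK(\gamma)=\FK(\delta)$. It vanishes over $[0,1]$ and over~$\{1\}$. Over $V\defeq[0,1)$, it is induced by~$\beta$ and hence is non-zero on $\K_0(\blank;\Z/2)$.

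Suppose that $\varphi\in\E_0(X;A,B)$ induces~$\alpha$. Since $A(X)$ and $A(\{1\})$ are $\E$-equivalent to~$\C$, both $\varphi(X)$ and $\varphi(\{1\})$ vanish. Pass to the two-point space $P=\{V,X\}$ and use the extension $i_VB(V)\into B\prto i_XB(\{1\})$. By~\eqref{eq:adjoint}, $\varphi(\{1\})=0$ implies that $\varphi$ comes from an element of
\[
\E_0\bigl(P;A,i_VB(V)\bigr)\cong\K_0\bigl(B(V)\bigr).
\]
Its image in $\K_0(B(X))$ is $\varphi(X)=0$, and $\K_0(B(V))\to\K_0(B(X))$ is injective because $\K_1(\Cuntz_3)=0$. So $\varphi$ vanishes over~$P$. Then $\varphi(V)=0$, a contradiction.
\end{example}

\begin{theorem}\label{the:sharp}
Let $X$ be a compact metrisable space.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The map $\E_0(X;A,B)\to\Hom(\FK(A),\FK(B))$ is surjective for all $A,B\in\Boot(X)$ if and only if $X$ is totally disconnected.
\item If $\dim X\ge2$, then $\Boot(X)$ contains two continuous fields of stable Kirchberg algebras with isomorphic $\FK$ that are not isomorphic over~$X$.
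\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be totally disconnected. By \cite[Theorem~6.11]{DM}, a homomorphism of $\FK$ agrees over clopen sets with one induced by $\E_0(X;A,B)$. The two agree everywhere by~\eqref{eq:limit}.

Otherwise, $X$ contains a continuum with more than one point. If it is locally connected, then it contains an arc \cite[Theorem~8.23]{Nadler}, and we place Example~\ref{exa:arc} on this arc. If not, then it contains continua $Z_n$ that converge to a continuum~$Z_\infty$ with more than one point and are disjoint from it \cite[Theorem~5.12]{Nadler}. A subsequence is pairwise disjoint. The isomorphism of Example~\ref{exa:continua} does not lift, since a lifting would be invertible by~\ref{E3}. This proves~(a).

Let $\dim X\ge2$. Since the covering and small inductive dimensions of~$X$ agree, there is a point around which all sufficiently small metric spheres have positive dimension. Hence $X$ contains uncountably many disjoint continua with more than one point. The Hausdorff metric is separable, so that one of them is a limit of others. Thus Example~\ref{exa:continua} applies. By Theorem~\ref{the:range} and Corollary~\ref{cor:lift}, its two algebras are $\E(X)$-equivalent to tight, nuclear, stable, $\Cuntz_\infty$-absorbing ones. Since $X$ is Hausdorff, these are continuous fields of stable Kirchberg algebras.
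\end{proof}

\end{document}
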